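\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\d{\partial}
\def\CS{\operatorname{CS}}
\def\gr{\operatorname{gr}}
\def\ind{\operatorname{ind}}
\def\Hol{\operatorname{Hol}}
\def\id{\operatorname{id}}
\def\Fh{\widehat{F}}

\title{Unlinking number and cabling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known lower bounds on the number of crossing changes needed to undo a cable of an arbitrary nontrivial knot are linear in the number of strands, while the obvious upper bound is quadratic. We close this gap for parallel cables: the $p$-component parallel of any nontrivial knot has unlinking number at least $p^2/16$. A similar bound holds for satellite links with many components of odd winding number. The proof studies the instanton complex of the 3-sphere with a large holonomy perturbation along the link, and compares two versions of Floer's exact triangle.
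\end{abstract}

\maketitle

\section{Introduction}

The effect of satellite operations on the unknotting number is poorly understood, and cabling is the natural first case to test. Write $u(L)$ for the unlinking number of a link $L$, which for a knot is the unknotting number. Write $K_{p,q}$ for the $(p,q)$-cable of a knot $K$, where $p\geq 1$ counts the strands in the longitudinal direction. We allow $p$ and $q$ to have a common factor. Thus $K_{p,q}$ has $\gcd(p,q)$ components, and $K_{p,0}$ consists of $p$ parallel copies of $K$ with pairwise linking numbers zero.

Hom--Lidman--Park \cite{HLP} proved that a cable knot $K_{p,q}$ of a nontrivial knot has unknotting number at least $p$, and asked whether there is a formula for it. In the other direction, each crossing change of $K$ can be imitated by $p^2$ crossing changes of the cable. So even the order of growth in $p$ is in question. We determine it for parallel cables.

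\begin{theorem}\label{thm:main}
If $K$ is a nontrivial knot, then for every $p\geq 1$,
\[ \frac{p^2}{16}\;\leq\; u(K_{p,0})\;\leq\;(2p^2-p)\,u(K). \]
\end{theorem}

Since its components are knotted, $K_{p,0}$ plainly needs $p$ crossing changes, but we know of no earlier superlinear bound. Following Scharlemann--Thompson \cite{ST}, who showed that a satellite knot of nonzero winding number has unknotting number at least $2$, bounds for satellite knots were obtained in \cite{HLP, Bodish, CZZ} from the knot Floer torsion order of Alishahi--Eftekhary \cite{AE}. That invariant is smaller than the bridge index \cite{JMZ}, so it grows at most linearly under cabling. Links with zero linking numbers whose unlinking number is quadratic in the number of components appear in the study of Milnor invariants by Bosman--Davis--Martin--Vance \cite{BDMV}. Milnor invariants say nothing here, because $K_{p,0}$ is a boundary link. The closest analogue of Theorem~\ref{thm:main} is the quadratic bound of Freedman--He \cite{FH} on the crossing number of a satellite.

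The lower bound is a case of the following result. A \emph{pattern} $P$ is a link in the solid torus, $P(K)$ is its untwisted satellite with companion $K$, and $U$ is the unknot.

\begin{theorem}\label{thm:pattern}
If $K$ is a nontrivial knot and $P$ has $d$ components of odd winding number, then
\[ u(P(K))+u(P(U))\geq \frac{d^2}{16}. \]
In particular, $u(P(K))\geq d^2/16$ whenever $P(U)$ is an unlink.
\end{theorem}

Our tool is the Chern--Simons filtration on instanton Floer homology. A link $L\subset S^3$ and a class function $h\colon SU(2)\to\R$ determine a perturbation of the Chern--Simons functional, obtained by applying $h$ to the holonomy around each component of $L$. The perturbation does not change the Floer homology, but it does change the filtered complex. We record the largest drop in the filtration needed to express a boundary as a boundary. This is the \emph{depth} $\beta(L,h)$; see Definitions~\ref{def:depth} and~\ref{def:linkdepth}.

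Give $SU(2)$ the bi-invariant metric in which the distance from $1$ to $-1$ is $1/\sqrt2$. We prove two estimates.

\begin{proposition}\label{prop:upper}
If $|\nabla h|\leq\tau$, then $\beta(L,h)\leq 4\tau^2 u(L)$ for every link $L$.
\end{proposition}

\begin{proposition}\label{prop:lower}
Let $K$ be a nontrivial knot, and let $P$ be a pattern with $d$ components, all of odd winding number. After possibly mirroring both $K$ and $P$, every class function $h$ with $|\nabla h|\leq \tau$ satisfies
\[ \beta(P(K),h)\geq d\,|h(1)-h(-1)|-\tfrac12-4\tau^2u(P(U)). \]
\end{proposition}

Here is the idea. A critical point of the perturbed functional is flat except for a flux of size at most $\tau$ along each component. When two strands cross, the critical values change by the product of two such fluxes, which is quadratic in $\tau$. This gives Proposition~\ref{prop:upper}.

For Proposition~\ref{prop:lower}, perform surgery on a curve parallel to the companion. After $0$-surgery the link lies in a ball, and the holonomy around the companion is $1$ or $-1$ according to the choice of bundle. So the perturbation shifts the filtration by about $d\,h(1)$ for one bundle and $d\,h(-1)$ for the other. Each bundle fits into an exact triangle with $S^3$ and with $1$-surgery. If the depth for $S^3$ were small, the filtration for $1$-surgery would have to shift by both amounts. The discrepancy is linear in $d\tau$, and taking $\tau$ of order $1/d$ gives the theorem.

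Several ingredients come from elsewhere. Large holonomy perturbations along a knot go back to Floer's work on surgery \cite{Floer, BD} and were used by Kronheimer--Mrowka in \cite{KM04}. The depth, and its stability under continuation maps, are adapted from Usher's work on Hofer geometry \cite{Usher}. The Chern--Simons filtration is developed in \cite{NST}. It has been applied to crossing changes through singular instantons \cite{DS, IPT}, and combined with a surgery triangle in \cite{DML}. The nontriviality of $K$ enters only through a theorem of Baldwin--Sivek \cite{BS}.

\subsection{More applications}
Linking numbers account for the remaining cable links, so Theorem~\ref{thm:main} gives a bound for all of them.

\begin{corollary}\label{cor:cables}
If $K$ is a nontrivial knot, then $u(K_{p,q})\geq \gcd(p,q)^2/16$.
\end{corollary}

The bound is three-dimensional in nature. If $K$ is slice, then $K_{p,0}$ bounds disjoint disks in $B^4$, so every lower bound that comes from four-dimensional clasp numbers vanishes. The bound is also invisible to the untwisting number, in the spirit of \cite[Corollary 1.8]{HLP}.

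\begin{corollary}\label{cor:twist}
If $u(K)=1$, then $K_{p,0}$ is unlinked by one null-homologous full twist on $2p$ strands, while $p^2/16\leq u(K_{p,0})\leq 2p^2-p$.
\end{corollary}

Finally, the crossing changes cannot be concentrated on a few components.

\begin{corollary}\label{cor:spread}
Let $K$ be a nontrivial knot. In any unlinking sequence for $K_{p,0}$, more than half of the components take part in at least $p/32$ crossing changes each.
\end{corollary}

\subsection{Some open problems}
Our results have content only for links with several components. They do not improve the known bounds for cable \emph{knots}. In particular, we do not settle the conjecture of \cite{HLP} that a satellite knot of winding number $w$ has unknotting number at least $w+1$. The obstacle is that a perturbation along a single loop has oscillation at most $\tau/\sqrt2$, which is smaller than the loss of $1/2$ in Proposition~\ref{prop:lower} unless $\tau$ is large.

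\begin{question}
Does $u(K_{p,1})$ grow quadratically in $p$ for every nontrivial knot $K$?
\end{question}

\begin{question}
Does Theorem~\ref{thm:pattern} hold, with some constant, for components of any nonzero winding number and without the term $u(P(U))$?
\end{question}

\section*{Organization}
Section~\ref{sec:filtered} sets up the filtered complexes and proves Proposition~\ref{prop:upper}. Section~\ref{sec:cables} proves a filtered form of Floer's exact triangle and derives Proposition~\ref{prop:lower} from it. Section~\ref{sec:applications} contains the proofs of the theorems and corollaries.

\section{Filtered instanton complexes}\label{sec:filtered}

We assume familiarity with instanton homology for admissible bundles, as in \cite{Donaldson}, \cite[Section 3]{KM11} and \cite[Section 4]{Scaduto}. Coefficients are in $\F=\Z/2$, and connections are taken modulo determinant-one gauge transformations.

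Throughout, $Y$ is a closed, connected, oriented Riemannian 3-manifold with a $T^3$ connected summand. It carries an $SO(3)$-bundle that is nontrivial on a 2-torus in this summand. All links and balls in $Y$ are disjoint from the summand. We write $I(Y)$ for the instanton homology.

\subsection{Holonomy perturbations along links}\label{sec:perturbations}
On $\mathfrak{su}(2)$ we use the inner product $\langle X,X'\rangle=-\operatorname{tr}(XX')/4\pi^2$. Then $1$ and $-1$ are at distance $1/\sqrt2$ in $SU(2)$. The Chern--Simons functional, defined modulo $\Z$, has derivative
\[ d\CS_A(b)=\int_Y\langle F_A\wedge b\rangle. \]
The charge of a connection on a 4-manifold is $\kappa(A)=-\frac12\int\langle F_A\wedge F_A\rangle$.

Fix a nonnegative 2-form $\nu$ of integral one, supported in the interior of $D^2$. Let $S$ be a disjoint union of $d$ solid tori $S^1\times D^2$, and let $q=(q_1,\dots,q_d)\colon S\to Y$ be an orientation-preserving immersion. Fix a lift of the bundle to $SU(2)$ over a region containing $q(S)$. Given smooth class functions $h_i\colon SU(2)\to \R$ with $|\nabla h_i|\leq\tau$, put
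\begin{equation}\label{eq:f}
f(A)=\sum_{i=1}^d\int_{z\in D^2}h_i\big(\Hol_{q_i(\cdot,z)}(A)\big)\,\nu .
\end{equation}
When $q$ parametrizes a tubular neighborhood of a framed link, we call $f$ a \emph{perturbation along the link}.

The first variation of holonomy gives
\begin{equation}\label{eq:df}
df_A(b)=\int_S\nu\wedge\langle\xi_A,q^*b\rangle,\qquad |\xi_A|\leq\tau.
\end{equation}
Up to sign, $\xi_A(x)$ is the gradient of $h_i$ at the holonomy of the loop based at $x\in S$, translated to the Lie algebra. Let $\Xi_A=q_*(\xi_A\nu)$, where $q_*$ sums over the local sheets of $q$. The gradient of $\CS+f$ is then $*\Fh_A$, where
\[ \Fh_A=F_A+\Xi_A. \]

After a small generic holonomy perturbation is added to $f$, the critical points of $\CS+f$ are nondegenerate and finite in number. They generate a complex $C(f)$ whose differential counts index one solutions of $\dot A=-*\Fh_A$. A path of perturbations gives a continuation map, which is a homotopy equivalence and is independent of the path up to homotopy. We use these maps to identify the homology of each $C(f)$ with $I(Y)$.

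We do not assume that $f$ is small. The compactness, transversality and gluing theory in \cite[Section 3]{KM11} applies to holonomy perturbations of any size, and \cite{Kronheimer} treats holonomy perturbations on 4-manifolds. Smallness is needed there only to exclude reducible critical points. In our setting a critical point of $\CS+f$ is flat on the 2-torus where the bundle is nontrivial, so it is irreducible. This persists under a further small perturbation.

The auxiliary perturbations used for transversality, on 3-manifolds and on cobordisms, may be taken arbitrarily small. They add errors to our inequalities that tend to zero with their size, and we leave these errors out of the notation.

\subsection{Action and depth}
Fix a reference connection and a reference operator. They give each connection $\alpha$ a real value $\CS(\alpha)$, and each nondegenerate critical point an integer $\gr(\alpha)$ defined by spectral flow. Our convention is that a trajectory from $\alpha$ to $\alpha'$ has index $\gr(\alpha)-\gr(\alpha')$. A gauge transformation that changes $\CS$ by $k$ changes $\gr$ by $8k$. Hence the \emph{action}
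\[ a(\alpha)=\CS(\alpha)+f(\alpha)-\tfrac18\gr(\alpha) \]
is a well-defined real number for each generator of $C(f)$. For a chain $c$, let $\ell(c)$ be the largest action of a generator occurring in $c$, with $\ell(0)=-\infty$.

\begin{definition}\label{def:depth}
For nonzero $x\in I(Y)$, let $\ell_f(x)$ be the least value of $\ell$ on a cycle in $C(f)$ representing $x$. The \emph{depth} $\beta(f)$ is the least $\beta\geq0$ such that every boundary $b\in C(f)$ can be written as $b=\d c$ with
\[ \ell(c)\leq\ell(b)+\beta-\tfrac18. \]
\end{definition}

The term $\frac18$ compensates for the change in $\gr$. Changing the reference data adds to $a$ a constant independent of $f$. This affects neither $\beta(f)$ nor the difference $\ell_f(x)-\ell_0(x)$.

The next lemma says that, when a perturbation is deformed, only the rate of change near the critical set matters.

\begin{lemma}\label{lem:speed}
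Let $f_t$, $t\in[0,1]$, be a smooth path of holonomy perturbations, and let $*\Fh_{A,t}$ be the gradient of $\CS+f_t$. Suppose there are a constant $M$ and a continuous function $\rho\geq0$ such that
\begin{equation}\label{eq:speed}
|\d_tf_t(A)|\leq\rho(t)+M\|\Fh_{A,t}\|_{L^2}
\end{equation}
for all $A$ and $t$. Put $r=\int_0^1\rho$. Then, for all nonzero $x\in I(Y)$,
\[ |\ell_{f_1}(x)-\ell_{f_0}(x)|\leq r\qquad\text{and}\qquad|\beta(f_1)-\beta(f_0)|\leq 2r. \]
\end{lemma}

\begin{proof}
Let $t(s)$ be a path in $[0,1]$ that is constant for $|s|$ large and satisfies $|t'|\leq\epsilon$. Along a solution of $\dot A=-*\Fh_{A,t(s)}$ we have
\begin{align*}
\frac{d}{ds}(\CS+f_{t(s)})(A)&=-\|\Fh_{A,t}\|_{L^2}^2+t'\,\d_tf_t(A)\\
&\leq |t'|\,\rho(t)+\tfrac14M^2|t'|^2\;\leq\;|t'|\big(\rho(t)+\tfrac14M^2\epsilon\big).
\end{align*}
Put $r'=r+\frac14M^2\epsilon$. Using monotone paths, we obtain continuation maps $\Phi\colon C(f_0)\to C(f_1)$ and $\Psi\colon C(f_1)\to C(f_0)$ that raise $\ell$ by at most $r'$. Letting $\epsilon\to0$ proves the first claim.

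A homotopy $\Theta$ from $\Psi\Phi$ to the identity counts solutions of index $-1$ for a one-parameter family of paths. These run from $0$ to an intermediate value and back. At one end of the family the path is constant, and at the other it reaches $1$ and pauses there for an arbitrarily long time. We may keep $|t'|\leq\epsilon$ throughout, so $\Theta$ raises $\ell$ by at most $2r'-\frac18$.

Let $b\in C(f_0)$ be a boundary. Choose $c$ with $\d c=\Phi b$ and $\ell(c)\leq\ell(b)+r'+\beta(f_1)-\frac18$. Then $b=\d(\Psi c+\Theta b)$, and
\[ \ell(\Psi c+\Theta b)\leq \ell(b)+2r'+\beta(f_1)-\tfrac18. \]
Thus $\beta(f_0)\leq\beta(f_1)+2r'$. Let $\epsilon\to0$, and exchange the roles of $f_0$ and $f_1$.
\end{proof}

Applying the lemma to a linear path with $M=0$ shows that $\ell_f(x)$ and $\beta(f)$ are Lipschitz in the uniform norm of $f$. They therefore have limits as the auxiliary perturbation tends to zero. From now on the notation refers to these limits.

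\begin{definition}\label{def:linkdepth}
For a link $L\subset S^3$ and a class function $h$, let $\beta(L,h)$ be the depth of the perturbation along $L$ in $S^3\#T^3$. Here each component has its Seifert framing, and every $h_i$ equals $h$.
\end{definition}

Lemma~\ref{lem:crossing} below shows that this does not depend on the tubular neighborhood. The unperturbed complex of $S^3\#T^3$ has two generators, whose degrees differ by $4$, and zero differential. Hence
\begin{equation}\label{eq:T3}
\dim I(S^3\#T^3)=2\qquad\text{and}\qquad\beta(0)=0\ \text{ on } S^3\#T^3.
\end{equation}

\subsection{Crossing changes}
In this subsection all links lie in a ball $B\subset Y$, and holonomy is computed with the unique $SU(2)$ lift over $B$. A crossing change of a framed link means one that keeps the blackboard framing.

\begin{lemma}\label{lem:crossing}
Suppose two framed links in $B$ are related by isotopy and $n$ crossing changes. Then the perturbations along them, defined with the same functions $h_i$, are joined by a path satisfying \eqref{eq:speed} with $\int\rho\leq n\tau^2$.
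\end{lemma}

\begin{proof}
Let $q_t$ be a path of immersions with velocity $v$. To first order, moving a loop by $v$ has the same effect on the conjugacy class of its holonomy as adding $\iota_vF_A$ to $A$. By \eqref{eq:df},
\[ \d_tf_t(A)=\int_S\nu\wedge\langle\xi_A,q_t^*\iota_v\Fh_{A,t}\rangle-\int_S\nu\wedge\langle\xi_A,q_t^*\iota_v\Xi_A\rangle. \]
Since $|\xi_A|\leq\tau$, the first integral is at most $M\|\Fh_{A,t}\|_{L^2}$ in absolute value, where $M$ depends only on $\tau$ and the path $q_t$.

The second integral is a sum over ordered pairs of sheets of $q_t$ through the same point of $Y$. A sheet paired with itself contributes nothing, because $\nu\wedge\iota_v\nu=\frac12\iota_v(\nu\wedge\nu)=0$. So we may take $\rho=0$ during an isotopy of embeddings.

After an isotopy, we can perform each crossing change in the following model. In a cube with coordinates $(x_1,x_2,x_3)$, one tube is stationary and its loops are parallel to the $x_1$-axis. The loops of the other tube are parallel to the $x_2$-axis, and this tube is translated through the first by a monotone displacement $e(t)$ in the $x_3$ direction. There are no other overlaps. The form $\nu$ pushes forward on the two tubes to
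\[ g_1(x_2,x_3)\,dx_2\wedge dx_3\qquad\text{and}\qquad g_2(x_3-e(t),x_1)\,dx_3\wedge dx_1, \]
where $|g_1|$ and $|g_2|$ each have integral one. Only the moving tube has $v\neq0$. The second integral is therefore bounded by
\[ \rho(t)=\tau^2|e'(t)|\int|g_1(x_2,x_3)\,g_2(x_3-e(t),x_1)|\,dx_1\,dx_2\,dx_3. \]
Integrating in $t$ gives $\tau^2$.
\end{proof}

\begin{lemma}\label{lem:unlink}
Let $f$ be a perturbation along a $0$-framed unlink in $B$, and put $c=\sum_i h_i(1)$. Then $\beta(f)=\beta(0)$, and $\ell_f(x)=\ell_0(x)+c$ for all nonzero $x$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:speed} and Lemma~\ref{lem:crossing} with $n=0$, we may assume that the tubes lie in disjoint balls, each with cylindrical coordinates $(R,\theta,z)$ in which the loops are the circles of constant $R$ and $z$. Each loop bounds a horizontal disk $D$. The form $\Xi_A$ is a multiple of $dR\wedge dz$, so it restricts to zero on $D$.

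Consider the path $f_t=t(f-c)$, for which $\Fh_{A,t}=F_A+t\,\Xi_A$. The distance from the holonomy around $\d D$ to the identity is at most the integral over $D$ of the norm of the restricted curvature. Therefore
\[ |h_i(\Hol_{\d D}(A))-h_i(1)|\leq\tau\int_D\big|F_A|_D\big|=\tau\int_D\big|\Fh_{A,t}|_D\big|. \]
Now integrate against $\nu$. The heights of the disks are distributed with bounded density, so
\[ |\d_tf_t(A)|=|f(A)-c|\leq M\|\Fh_{A,t}\|_{L^2} \]
for some constant $M$. Lemma~\ref{lem:speed} applies with $\rho=0$.
\end{proof}

\begin{proposition}\label{prop:ball}
Let $f$ be a perturbation along a link $L\subset B$ whose components have their Seifert framings. Then, for all nonzero $x\in I(Y)$,
\[ \Big|\ell_f(x)-\ell_0(x)-\sum_ih_i(1)\Big|\leq2\tau^2u(L)\qquad\text{and}\qquad|\beta(f)-\beta(0)|\leq4\tau^2u(L). \]
\end{proposition}

\begin{proof}
Perform a minimal unlinking sequence inside $B$. A crossing change between different components preserves the framings. A crossing change of a component with itself alters its framing by $\pm2$. We can correct this with one more crossing change, by introducing a cancelling pair of kinks and switching one of them. So at most $2u(L)$ crossing changes take $L$ to the $0$-framed unlink. The result follows from Lemmas~\ref{lem:speed}, \ref{lem:crossing} and~\ref{lem:unlink}.
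\end{proof}

Together with \eqref{eq:T3}, this proves Proposition~\ref{prop:upper}.

\section{Cables}\label{sec:cables}

Let $V$ be a tubular neighborhood of $K$, and let $J$ be a Seifert longitude of $V$ pushed slightly outside $V$. Thus $J$ is a parallel copy of $K$. Put
\[ Y_0=S^3_0(J)\#T^3,\qquad Y_1=S^3_1(J)\#T^3,\qquad Y_2=S^3\#T^3, \]
with indices read modulo $3$. Let $X$ be the exterior of $J$ in $S^3$ with the connected sum ball removed. Then $V\subset X\subset Y_i$ for each $i$. We choose metrics that agree on a neighborhood $N\subset X$ of $V$.

Any $SO(3)$-bundle over $X$ has two lifts to $SU(2)$. Every loop in $V$ is null-homologous in $X$, so the two lifts give it the same holonomy. Hence tubes in $V$ and functions $h_i$ determine a perturbation $f$ on each $Y_i$, and this perturbation is respected by all bundle isomorphisms.

Let $\omega\subset Y_2$ be a closed 1-manifold, disjoint from $J$, that is dual to $w_2$ of the bundle on $Y_2$. Let $\mu$ be the core of the surgery torus in $Y_0$. Equip $Y_0$ and $Y_1$ with the bundles dual to $\omega\cup\mu$ and $\omega$, respectively. Floer's theorem \cite{Floer, BD}, in the form \cite[Theorem 2.1]{Scaduto}, gives an exact triangle
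\begin{equation}\label{eq:triangle}
\cdots\longrightarrow I(Y_0)\xrightarrow{\ \phi_{0*}\ }I(Y_1)\xrightarrow{\ \phi_{1*}\ }I(Y_2)\xrightarrow{\ \phi_{2*}\ }I(Y_0)\longrightarrow\cdots
\end{equation}
whose maps are induced by 2-handle cobordisms $W_i\colon Y_i\to Y_{i+1}$. For nonzero $x$ in the image of $\phi_{0*}$, put
\[ m_f(x)=\min\{\ell_f(y)\mid\phi_{0*}y=x\}. \]
The following proposition says that the filtration on $Y_0$ controls the filtration on $Y_1$, up to the depth on $Y_2$.

\begin{proposition}\label{prop:triangle}
The additive constants in the actions can be chosen, independently of $f$, so that the following holds. For every perturbation $f$ of the form \eqref{eq:f} with tubes in $V$, and every nonzero $x$ in the image of $\phi_{0*}$,
\[ \ell_f(x)\leq m_f(x)\leq\ell_f(x)+\tfrac14+\beta(f), \]
where $\beta(f)$ is the depth on $Y_2$.
\end{proposition}

We postpone the proof and first derive Proposition~\ref{prop:lower}, which we restate.

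\begin{proposition}\label{prop:lowerbody}
Let $K$ be a nontrivial knot, and let $P$ be a pattern with $d$ components, all of odd winding number. After possibly mirroring both $K$ and $P$, every class function $h$ with $|\nabla h|\leq \tau$ satisfies
\[ \beta(P(K),h)\geq d\,|h(1)-h(-1)|-\tfrac12-4\tau^2u(P(U)). \]
\end{proposition}

\begin{proof}
Baldwin--Sivek \cite[Theorem 1.15]{BS} proved that if the framed instanton homology $I^\#(S^3_1(K);\mathbb{C})$ is one-dimensional and $K$ is nontrivial, then $K$ is fibered and strongly quasipositive of genus one. That is, $K$ is the right-handed trefoil. After mirroring we may assume that this is not the case. The group $I^\#(S^3_1(K))$ has Euler characteristic one, and $I(Y_1)$ consists of two copies of it \cite[Section 1]{Scaduto}. By the universal coefficient theorem,
\begin{equation}\label{eq:six}
\dim_\F I(Y_1)\geq6.
\end{equation}

Let $f$ be the perturbation along $P(K)\subset V$ with Seifert framings and with every $h_i$ equal to $h$. Its depth on $Y_2$ is $\beta(P(K),h)$.

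\emph{Two triangles.} Let $\gamma$ be a circle factor of $T^3$ and let $m$ be a meridian of $J$. We use \eqref{eq:triangle} twice. The choice $\omega=\gamma\cup m$ gives a bundle on $Y_0$ that is trivial over the summand $S^3_0(J)$; call this the $+$ case. The choice $\omega=\gamma$ gives a bundle that is nontrivial over $S^3_0(J)$; call this the $-$ case.

The curve $m$ is null-homologous in $Y_1$ and in $Y_2$, so the two choices give isomorphic bundles on these manifolds. We identify them. This identification preserves $f$, the depth on $Y_2$, and the function
\[ \delta(x)=\ell_f(x)-\ell_0(x),\qquad 0\neq x\in I(Y_1). \]
By exactness and \eqref{eq:T3}, each of the two maps $\phi_{0*}^{\pm}$ has image of codimension at most $2$ in $I(Y_1)$. By \eqref{eq:six}, there is a nonzero class $x$ that lies in both images.

\emph{The filtration on $Y_0$.} The annulus between the longitude of $V$ and $J$ induces the Seifert framing on $J$. In $Y_0$ it therefore extends to a disk $\Delta$ bounded by the longitude of $V$. A regular neighborhood $B$ of $V\cup\Delta$ is a ball, in which $V$ is a standard solid torus. The link $P(K)\subset V$ is thus a copy of $P(U)$ in $B$, and its framings are again the Seifert framings.

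We compare, over $V$, the $SU(2)$ lift coming from $X$ with the one coming from $B$. They agree exactly when the lift over $X$ extends over the meridian disk of the surgery torus. This happens exactly when $w_2$ vanishes on $S^3_0(J)$. So the lifts agree in the $+$ case. In the $-$ case they differ by the nonzero class in $H^1(V;\Z/2)$, and the two holonomies around a loop of odd winding number differ by a sign.

It follows that, in terms of the lift over $B$, the function $f$ is the perturbation along $P(U)$ with $h_i(g)=h(\pm g)$. Put $e=2\tau^2u(P(U))$. Proposition~\ref{prop:ball} gives
\[ |\ell_f(y)-\ell_0(y)-d\,h(\pm1)|\leq e \]
for every nonzero $y\in I(Y_0)$ in the $\pm$ case. Minimizing over the preimages of $x$, we get
\begin{equation}\label{eq:mshift}
|m^\pm_f(x)-m^\pm_0(x)-d\,h(\pm1)|\leq e.
\end{equation}

\emph{Comparison.} Apply Proposition~\ref{prop:triangle} to $f$ and to $0$, recalling that $\beta(0)=0$ on $Y_2$. With \eqref{eq:mshift}, this gives
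\[ d\,h(\pm1)-e-\tfrac14-\beta(f)\;\leq\;\delta(x)\;\leq\; d\,h(\pm1)+e+\tfrac14 \]
for both signs. Combine the left inequality for one sign with the right inequality for the other. The result is
\[ d\,|h(1)-h(-1)|\leq\beta(f)+\tfrac12+2e. \qedhere\]
\end{proof}

To prove Proposition~\ref{prop:triangle}, we need to know how cobordism maps change the action. Let $W\colon Y\to Y'$ be a cobordism with a bundle and with cylindrical ends attached. The index formula and the additivity of spectral flow give a constant $c_W$, independent of the perturbations, such that
\begin{equation}\label{eq:cW}
\kappa(A)-\tfrac18\ind(A)=(\CS-\tfrac18\gr)(\alpha)-(\CS-\tfrac18\gr)(\alpha')+c_W
\end{equation}
for every connection $A$ with nondegenerate limits $\alpha$ and $\alpha'$. These constants add under composition.

Suppose that $Y'=Y$, with the same bundle and reference data. Taking $\alpha=\alpha'$ and gluing the two ends together, the index formula for closed manifolds gives $\ind(A)=8\kappa(A)-\frac32(\chi(W)+\sigma(W))$. Hence
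\begin{equation}\label{eq:closed}
c_W=\tfrac3{16}\big(\chi(W)+\sigma(W)\big).
\end{equation}

\begin{lemma}\label{lem:energy}
Suppose that $W$ contains a Riemannian product $\R\times N$, over which the bundle is pulled back from $N$, and that the tubes defining $f$ lie in $N$. Define $\Xi_A$ on each slice of $\R\times N$ and extend it by zero. If $A$ is a solution of
\begin{equation}\label{eq:ASD}
(F_A+\Xi_A)^+=0
\end{equation}
with limits $\alpha$ and $\alpha'$, then $a(\alpha')\leq a(\alpha)+c_W+\frac18\ind(A)$.
\end{lemma}

\begin{proof}
The form $\Xi_A$ has no component in the $\R$ direction, so $\langle\Xi_A\wedge\Xi_A\rangle=0$. Working in temporal gauge on $\R\times N$, equation \eqref{eq:df} gives
\[ \int_W\langle F_A\wedge\Xi_A\rangle=\int_\R\frac{d}{ds}f(A(s))\,ds=f(\alpha')-f(\alpha). \]
Since $F_A+\Xi_A$ is anti-self-dual,
\[ 0\leq\tfrac12\|F_A+\Xi_A\|_{L^2}^2=\kappa(A)+f(\alpha)-f(\alpha'). \]
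Now substitute \eqref{eq:cW}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triangle}]
We use the chain-level form of the triangle, established in \cite[Sections 3 and 5]{Scaduto}. Write $C_i$ for the complex of $Y_i$. There are chain maps $\phi_i\colon C_i\to C_{i+1}$, counting instantons of index $0$ on $W_i$. There are also maps $\eta_i\colon C_i\to C_{i+2}$, counting instantons of index $-1$ over a one-parameter family of metrics on $W_i\cup W_{i+1}$. They satisfy
\begin{equation}\label{eq:identities}
\d\eta_i+\eta_i\d=\phi_{i+1}\phi_i\qquad\text{and}\qquad\phi_{i+2}\eta_i+\eta_{i+1}\phi_i\simeq\id.
\end{equation}
The triple composite $W=W_0\cup W_1\cup W_2$ is obtained from $[0,1]\times Y_0$ by removing a copy of $S^1\times D^3$, lying over the surgery torus, and inserting $\overline{\mathbb{CP}}{}^2\setminus(S^1\times D^3)$.

We need \eqref{eq:identities} for the complexes $C_i=C_i(f)$, with the instanton equation replaced by \eqref{eq:ASD}. The proof in \cite{Scaduto} carries over, for the following reasons.
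\begin{enumerate}
\item The cobordisms and their bundles are products over the exterior of $J$. The hypersurfaces that are stretched are copies of the $Y_i$, together with 3-spheres and a copy of $S^1\times S^2$ that are disjoint from this product region. So every metric in the proof can be chosen to be a product on $\R\times N$, and \eqref{eq:ASD} makes sense throughout.
\item Compactness, transversality and gluing hold for \eqref{eq:ASD}, as recalled in Section~\ref{sec:perturbations}. The dimension counts depend only on indices.
\item The only explicit moduli spaces in the proof are those of reducible instantons on the pieces cut off by the 3-spheres and by $S^1\times S^2$. On these pieces $\Xi_A=0$, so they are unchanged.
\item The last step puts back $S^1\times D^3$, and compares $\phi_{i+2}\eta_i+\eta_{i+1}\phi_i$ with the map of the product cobordism. In our case the product carries the translation-invariant perturbation $f$, so its map is still the identity.
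\end{enumerate}
The usual homotopy, through the perturbations $tf$, shows that the $\phi_i$ commute with continuation maps on homology. They therefore induce the maps in \eqref{eq:triangle} for every $f$.

From the description of $W$ we have $\chi(W)=3$ and $\sigma(W)=-1$, so $c_W=\frac38$ by \eqref{eq:closed}. Add constants to the actions on $Y_1$ and $Y_2$ so that $c_{W_0}=c_{W_1}=0$. Then $c_{W_2}=\frac38$. By Lemma~\ref{lem:energy}:
\begin{itemize}
\item $\phi_0$ and $\phi_1$ do not raise $\ell$;
\item $\phi_2$ raises $\ell$ by at most $\frac38$;
\item $\eta_1$ raises $\ell$ by at most $\frac38-\frac18=\frac14$.
\end{itemize}
The first of these gives $\ell_f(x)\leq m_f(x)$.

For the other inequality, let $z\in C_1$ be a cycle representing $x$ with $\ell(z)=\ell_f(x)$. Write $z=\phi_0y+\d w$, where $y\in C_0$ is a cycle. By \eqref{eq:identities},
\[ \phi_1z=\d(\eta_0y+\phi_1w). \]
So $\phi_1z$ is a boundary in $C_2$, and there is a chain $b$ with
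\[ \d b=\phi_1z\qquad\text{and}\qquad\ell(b)\leq\ell(z)+\beta(f)-\tfrac18. \]
Put $y'=\eta_1z+\phi_2b\in C_0$. Then $\d y'=\phi_2\phi_1z+\phi_2\phi_1z=0$, and the bounds above give
\[ \ell(y')\leq\ell(z)+\tfrac14+\beta(f). \]

It remains to check that $[y']$ maps to $x$. The chain $b'=b+\eta_0y+\phi_1w$ is a cycle in $C_2$. Substituting for $z$ and $b$, we find
\begin{align*}
y'&=\eta_1\phi_0y+\eta_1\d w+\phi_2\eta_0y+\phi_2\phi_1w+\phi_2b'\\
&=(\eta_1\phi_0+\phi_2\eta_0)\,y+\d\eta_1w+\phi_2b'.
\end{align*}
By \eqref{eq:identities}, $[y']=[y]+\phi_{2*}[b']$. Since $\phi_{0*}\phi_{2*}=0$, we conclude that $\phi_{0*}[y']=x$. Hence $m_f(x)\leq\ell(y')$, as required.
\end{proof}

\section{Applications}\label{sec:applications}

We now deduce the results of the introduction, restating each one. We begin with Theorem~\ref{thm:pattern}.

\begin{theorem}\label{thm:patternbody}
If $K$ is a nontrivial knot and $P$ has $d$ components of odd winding number, then $u(P(K))+u(P(U))\geq d^2/16$.
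\end{theorem}

\begin{proof}
Deleting components does not increase the unlinking number, and mirroring preserves it. So we may assume that $P$ has exactly $d\geq1$ components and that the inequality of Proposition~\ref{prop:lowerbody} holds. Combining it with Proposition~\ref{prop:upper} gives
\[ 4\tau^2\big(u(P(K))+u(P(U))\big)\geq d\,|h(1)-h(-1)|-\tfrac12 \]
whenever $|\nabla h|\leq\tau$.

Take $\tau=\sqrt2/d$, and let $h$ be a smoothing of $\tau$ times the distance from the identity. Then $d\,|h(1)-h(-1)|$ can be made arbitrarily close to $d\tau/\sqrt2=1$. In the limit,
\[ \frac{8}{d^2}\big(u(P(K))+u(P(U))\big)\geq\frac12. \qedhere\]
\end{proof}

Next is Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:mainbody}
If $K$ is a nontrivial knot, then $p^2/16\leq u(K_{p,0})\leq(2p^2-p)\,u(K)$.
\end{theorem}

\begin{proof}
The pattern consisting of $p$ parallel cores has $p$ components of winding number one, and its satellite with companion $U$ is an unlink. The lower bound thus follows from Theorem~\ref{thm:patternbody}.

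For the upper bound, suppose that $K'$ differs from $K$ by one crossing change. Then $p^2$ crossing changes take $K_{p,0}$ to $K'_{p,\pm2p}$. Each of the two full twists can be removed by $\binom p2$ crossing changes. So $K_{p,0}$ is within $2p^2-p$ crossing changes of $K'_{p,0}$. Repeat this along an unknotting sequence for $K$.
\end{proof}

The remaining statements are Corollaries~\ref{cor:cables}, \ref{cor:twist} and~\ref{cor:spread}.

\begin{corollary}
If $K$ is a nontrivial knot, then $u(K_{p,q})\geq \gcd(p,q)^2/16$.
\end{corollary}

\begin{proof}
Put $d=\gcd(p,q)$. The case $q=0$ is Theorem~\ref{thm:mainbody}. If $d=1$, then $K_{p,q}$ is a nontrivial knot. Otherwise, any two components have linking number $pq/d^2\neq0$, so $u(K_{p,q})\geq\binom d2\geq d^2/4$.
\end{proof}

\begin{corollary}
If $u(K)=1$, then $K_{p,0}$ is unlinked by one null-homologous full twist on $2p$ strands, while $p^2/16\leq u(K_{p,0})\leq 2p^2-p$.
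\end{corollary}

\begin{proof}
The unknotting crossing change is a full twist along a circle that has linking number zero with $K$. This twist preserves the Seifert framing, so it takes $K_{p,0}$ to the unlink $U_{p,0}$. The inequalities are those of Theorem~\ref{thm:mainbody}.
\end{proof}

\begin{corollary}
Let $K$ be a nontrivial knot. In any unlinking sequence for $K_{p,0}$, more than half of the components take part in at least $p/32$ crossing changes each.
\end{corollary}

\begin{proof}
Suppose that $k\geq1$ components each take part in fewer than $p/32$ crossing changes. They form a copy of $K_{k,0}$, which is unlinked by fewer than $kp/32$ crossing changes. Theorem~\ref{thm:mainbody} gives $k^2/16<kp/32$, so $k<p/2$.
\end{proof}

\end{document}
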